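\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}[Lem]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Lem]{Remark}

\def\R{{\mathbb R}} \def\C{{\mathbb C}} \def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}} \def\P{{\mathbb P}} \def\M{{\mathbb M}}
\def\cB{{\mathcal B}} \def\cN{{\mathcal N}} \def\cW{{\mathcal W}}
\def\cA{{\mathcal A}} \def\vxi{{\boldsymbol\xi}} \def\e{\varepsilon}
\def\poly{\operatorname{poly}} \def\vol{\operatorname{vol}}
\def\dist{\operatorname{dist}}

\begin{document}

\title{A sharp B\'ezout bound for leaves of algebraic foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cB$ be a compact piece of an $n$-dimensional leaf of an algebraic foliation, and $V$ a subvariety of complementary dimension. Binyamini bounded $\#(\cB\cap V)$ by a polynomial in the degrees, the log-heights and the logarithm of the inverse distance to the unlikely intersection locus. We give explicit bounds involving neither heights nor this distance. Let $D$ bound the degrees of the equations, let $R$ bound the vector fields and their linearized flow along $\cB$, and put $E=\deg V\cdot D^{\dim V}(\log R)^n$. Then there are $O(E)$ real transversal intersections and $O(E^2)$ complex isolated ones.

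The real bound is optimal simultaneously in the degree and in $R$. It gives Noetherian systems the same order of growth as in Khovanskii's theorem on Pfaffian systems, and it extends to Betti numbers of arbitrary intersections. We show that $O(E)$ is false for complex points, whose number can be quadratic in $\deg V$. As an application we count algebraic points without blocks from nearby leaves.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

For a ball $\cB$ in a leaf of a foliation $\vxi$ over a number field, and a variety $V$ of complementary dimension, Binyamini \cite[Theorem~1]{B1} proved
\begin{equation}\label{eq:old}
  \#(\cB^2\cap V)=\poly(\delta_\vxi,\delta_V,\log R,\log\dist^{-1}(\cB,\Sigma_V)).
\end{equation}
Here $\delta_\vxi,\delta_V$ bound degrees and log-heights, $R$ bounds the ball, and $\Sigma_V$ is the locus where $V$ meets the leaves improperly. In this paper we look for the true shape of this estimate.

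The results are stated in \S\ref{sec:intro}. The upper bounds are proved in \S\S\ref{sec:box}--\ref{sec:proofs}, independently of \cite{B1}, and the lower bounds in \S\ref{sec:lower}. In \S\ref{sec:count} we apply them to algebraic points.

\subsection{Setup}

\subsubsection{The variety and the foliation}
Let $\M\subset\C^N$ be an irreducible variety of dimension $m$. Let $\vxi=(\xi_1,\dots,\xi_n)$, with $1\le n\le m$, be rational vector fields on $\C^N$ that are tangent to $\M$ and commute on $\M$. Fix a common denominator $\chi$, and let $\deg\vxi$ be the largest degree of $\chi$ and the numerators. All coefficients are arbitrary complex numbers. We write $\Theta_t$ for the time-one flow of $\sum t_i\xi_i$.

\subsubsection{Balls}
Let $B\subset\C^n$ be the open unit ball and $B^a$ the concentric ball of radius $1/a$. A \emph{$\vxi$-ball} $\cB$ is given by a holomorphic map $\phi$, from a neighborhood of $\bar B$ to the smooth locus of $\M\setminus\{\chi=0\}$, with $\partial\phi/\partial t_i=\xi_i(\phi)$. Its center is $p=\phi(0)$. Other radii are obtained by rescaling $\vxi$. We always count in the time coordinates:
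\[
  \cB^a\cap V:=\{t\in B^a:\phi(t)\in V\}.
\]
A point $t$ of this set is \emph{transversal} if $V$ is smooth at $\phi(t)$ and $\phi$ is transversal to $V$ in $\M$ at $t$. The ball is \emph{real} if $\M,\vxi,p$ are defined over $\R$. The subscript in $\cB_\R$ then restricts $t$ to $\R^n$.

\subsubsection{The size of a ball}
Let $U(t)$ be the $N\times N$ Jacobian matrix of $\Theta_t$ at $p$. For $R\ge3$ we say that $\cB$ has \emph{size at most $R$} if
\begin{enumerate}
\item[(S1)] $\chi\ne0$ and $\sum|\xi_i|^2\le R^2$ on the $1/R$-neighborhood of $\phi(\bar B)$ in $\C^N$;
\item[(S2)] $\|U(t)^{\pm1}\|\le R$ for $t\in\bar B$.
\end{enumerate}

\subsubsection{Degrees}
For a variety $W\subset\C^N$ of pure dimension $e$, let $d(W)$ be the least $d\ge1$ for which some $N-e$ polynomials of degree at most $d$ vanish on $W$ and have independent differentials at a generic point of each component. Generic projections to $\C^{e+1}$ show that $d(W)\le\deg W$. If $W$ is real, these polynomials can be taken real.

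\subsubsection{Asymptotic notation}
The constants in $O(\cdot)$ and $\poly(\cdot)$ are effective. They depend only on $N$ and on any subscripts shown.

\subsection{Statement of the main results}

\begin{Thm}\label{thm:main}
Let $\cB$ be a $\vxi$-ball of size at most $R$ and let $V\subset\M$ have pure codimension $n$. Put
\[
  E:=\deg V\cdot\bigl(d(V)+\deg\vxi\bigr)^{\dim V}\cdot(\log R)^n .
\]
\begin{enumerate}
\item[(a)] If $\cB$ and $V$ are real, then $\cB^2_\R\cap V$ has $O(E)$ transversal points.
\item[(b)] In general, $\cB^2\cap V$ has $O(E^2)$ isolated points, counted with multiplicities.
\end{enumerate}
\end{Thm}

The ball is allowed to meet $\Sigma_V$, in which case \eqref{eq:old} gives no information.

\begin{Rem}
For polynomial fields, (S1) holds with $\log R$ polynomial in the quantities $\delta_\vxi$ and $\log R$ of \eqref{eq:old}. Condition (S2) is new, and it does not involve $V$. By Gronwall's inequality $\log\|U^{\pm1}\|\le\sup_\cB\sum\|D\xi_i\|$. So for a fixed foliation the size is uniformly bounded over all balls in a compact set free of poles.

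If $\eta$ is a frame of $N$ vector fields commuting with $\vxi$, then $U(t)=\eta(\phi(t))\eta(p)^{-1}$. For a flat $\mathrm{GL}_r$-connection over an open subset of $\C^n$, such a frame is given by $\vxi$ and the generators of the group action. There (S2) only asks for a bound on the fundamental solution and its inverse.

Some such condition is necessary. Take $\xi=M(a\partial_b-b\partial_a)$ and $\phi=e^{-M}(\cos Mt,\sin Mt)$. Then (S1) holds with $R=O(M)$, yet $\cB^2_\R$ meets the line $a=0$ about $M/\pi$ times. In particular the distance cannot simply be deleted from \eqref{eq:old}. When $U$ is very large and $\Sigma_V$ is far away, \eqref{eq:old} may still be the better bound.
\end{Rem}

The next theorem treats intersections of any dimension. We write $b(X)$ for the sum of the Betti numbers of $X$ over a field.

\begin{Thm}\label{thm:betti}
Let $\cB$ have size at most $R$. Let $Q_i(t,x)$ be finitely many polynomials of degree at most $1$ in $t$ and at most $d$ in $x$. Put
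\begin{gather*}
  X:=\{t\in\C^n: |t|\le\tfrac12,\ Q_i(t,\phi(t))=0\text{ for all }i\},\\
  E':=\deg\M\cdot\bigl(d+d(\M)+\deg\vxi\bigr)^m\cdot(\log R)^n .
\end{gather*}
If $\cB$ and the $Q_i$ are real, then $b(X\cap\R^n)=O(E')$. In general $b(X)=O(E'^2)$.
\end{Thm}

The real bounds cannot be improved. Let $H_\M(d)$ be the dimension of the space of functions on $\M$ given by polynomials of degree at most $d$. Recall that $H_\M(d)\ge\binom{d+m}m$ and $H_\M(d)\sim\deg\M\cdot d^m/m!$.

\begin{Thm}\label{thm:sharp}
\begin{enumerate}
\item[(a)] Let $\cB$ be any real ball, Zariski dense in $\M$, with $\xi_1,\dots,\xi_n$ independent at $p$. For every $d$ there are $n$ real polynomials of degree at most $2d+1$ with at least $H_\M(d)$ nondegenerate common zeros on $\cB^2_\R$.
\item[(b)] Let $\M=\{a^2+b^2=1\}^n\times\C^{m-n}$ and $M\ge1$. There are real fields with $\deg\vxi\le2$ and a real ball with $\log R=O(M)$ for which the number of zeros in \textup{(a)} can be made at least $c_mM^nd^m$, where $c_m>0$.
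\end{enumerate}
\end{Thm}

Let $V$ be the union of those components of the common zero set in $\M$ that pass through these zeros. For large $d$, both $E$ and $E'$ are $O(\deg\M\cdot d^m(\log R)^n)$. Thus the exponent of $d$ is exact on every such leaf, and the exponents of $d$ and $\log R$ are attained together.

It is natural to hope that $O(E)$ also bounds the complex points. This is false.

\begin{Thm}\label{thm:square}
For every $q\ge1$ there is an irreducible curve $V\subset\M=\C^3$ of degree $2q+1$ with the following property. For every sufficiently large integer $\delta$ there are two commuting fields with $\deg\vxi\le2\delta$, and a ball of size at most $3$, such that $\cB^2\cap V$ has at least $q(q+1)\delta$ isolated points, counted with multiplicities.
\end{Thm}

Here $E=O(q\delta)$. Proposition~\ref{prop:curves} shows that $(\deg V)^2\deg\vxi$ is the exact order for curves in this setting. The foliation in Theorem~\ref{thm:square} varies. For a \emph{fixed} foliation and equations of degree $d$ we do not determine the complex exponent: our results place it between $m$ and $2m$.

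\subsection{Counting algebraic points}

The counting theorem \cite[Theorem~3]{B1} produces algebraic blocks that may lie only on nearby leaves, because of the distance term in \eqref{eq:old}. With Theorem~\ref{thm:betti} in place of \eqref{eq:old}, the same method stays on the given leaf.

\begin{Thm}\label{thm:count}
Let $\cB$ have size at most $R$. Let $V\subset\M$ and $\Phi:\C^N\to\C^{N'}$ be given by polynomials of degree at most $d$. Suppose that $f=\Phi\circ\phi$ is bounded by $R$ on $B$ and has discrete fibers on $X=\cB\cap V$. Remove from $f(X\cap B^4)$ each point at which $f(X)$ contains a positive-dimensional analytic branch of an algebraic variety. Among the remaining points, the number of those of degree at most $g$ and log-height at most $h$ is
\[
  \poly_{N'}(\deg\M,\deg\vxi,d,\log R,g,h).
\]
\end{Thm}

\subsection{Comparison with earlier bounds}

For $n$ equations of degrees $d_i$ over a Pfaffian chain of length $s$, Khovanskii \cite{Kh} bounds the number of nondegenerate real solutions by $C\,d_1\cdots d_n(\max d_i)^s$. He conjectured that effective bounds persist on compact sets for Noetherian chains, where the differential equations need not be triangular.

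The graph of a Noetherian chain is covered by $\vxi$-balls in its Zariski closure $\M$, and $m\le n+s$. Theorem~\ref{thm:main}(a) therefore gives the bound
\[
  C\,d_1\cdots d_n(\max d_i)^{m-n},
\]
with $C$ depending only on the chain and the compact set. So dropping triangularity costs nothing in the order of growth.

Gabrielov and Khovanskii \cite{GK} bounded multiplicities of isolated Noetherian intersections. The conjecture itself was proved by Novikov and Yakovenko \cite{NY} for $n=1$ and by Binyamini \cite{B2} in general. The bounds of \cite{NY,B2} need no distance term, but they are not polynomial in the degrees.

For $n=1$, Binyamini and Salant \cite{BS} bound the complex zeros of an integer polynomial $P$ on a Zariski dense trajectory by $C(\deg P+h(P))^N$, assuming a form of Nesterenko's D-property. For small heights this is better than Theorem~\ref{thm:main}(b).

Theorem~\ref{thm:sharp}(a) is an interpolation argument of the kind used in \cite{Bi} for a particular Pfaffian chain.

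\subsection{Sketch of the proof}

Near $\cB$ the leaf is the zero set of analytic first integrals $y$. The Rolle--Khovanskii induction \cite{Kh} replaces the equations $y_j=0$, one at a time, by Jacobian determinants. The final system involves the derivatives of $y$ but not its values. For Pfaffian systems this can be arranged to be algebraic. In general it is still transcendental.

Our observation is that $y$ may be replaced by $z=\varphi(y)$ for a random polynomial map $\varphi$ with $\varphi(0)=0$. The points we are counting remain solutions, while the derivatives of $z$ become free variables. In these variables the final system \emph{is} algebraic. Its average number of solutions is bounded by the volume of an algebraic set, and hence by a degree. Averaging Rolle's theorem over random linear maps is an established device for curves \cite{KY}. Here the average is over higher jets of first integrals.

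The factor $(\log R)^n$ comes from approximating a flow box by polynomials of degree $O(\log R)$ in the $n$ time variables.

\section{Flow boxes and first integrals}\label{sec:box}

From now on $T:=\log R$.

\subsection{An algebraic chart}

\begin{Lem}\label{lem:chart}
Let $\cB$ have size at most $R$. There is a polynomial map $u(t,x)=A(t)(x-\gamma(t))$, of degree $O(T)$ in $t$ and with $\|A(t)^{\pm1}\|\le R^{O(1)}$ for $|t|\le0.9$, and there is $\rho>0$, with the following properties. On
\[
  \Omega:=\{(t,x)\in\C^n\times\C^N:|t|<0.9,\ |u|<2\}
\]
we have $\chi\neq0$, the map $y:=\rho^{-1}(\Theta_{-t}(x)-p)$ is holomorphic, and
\begin{enumerate}
\item[(a)] $(t,\phi(t))\in\Omega$ and $y(t,\phi(t))=0$ for $|t|<0.9$;
\item[(b)] $|y-u|\le1/10$;
\item[(c)] $(\partial_{t_i}+\xi_i)y=0$ wherever $x\in\M$.
\end{enumerate}
If $\cB$ is real then so are $u$ and $y$.
\end{Lem}

\begin{proof}
Put $\kappa=10^{-4}$ and $\rho=\kappa R^{-6}$. Fix $t\in\bar B$ and let $\eta=\sum t_i\xi_i$. By (S1) and the Cauchy estimates, for $x\in\phi(\bar B)$ and $|a|\le1/(2R)$,
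\[
  |\eta(x+a)-\eta(x)-D\eta(x)a|\le2R^3|a|^2 .
\]
For $|y|\le4$ write the trajectory of $\eta$ through $p+\rho y$ as $\phi(st)+U(st)v(s)$, with $0\le s\le1$. The matrix $U(st)$ solves the variational equation. So as long as $|v|\le8\rho$, condition (S2) gives $|v'|\le2R^6|v|^2\le128\kappa\rho$. Hence the trajectory exists up to $s=1$, stays within $1/(2R)$ of $\phi(st)$, and
\[
  \Theta_t(p+\rho y)=\phi(t)+\rho\,U(t)(y+\sigma),\qquad|\sigma|\le128\kappa .
\]

Both $\phi-p$ and $U^{-1}$ are bounded by $R$ on $\bar B$. Therefore Taylor polynomials $\gamma$ of $\phi$ and $A_0$ of $U^{-1}$, of a suitable degree $O(T)$, satisfy
\[
  |\phi-\gamma|\le\frac{\kappa\rho}{2R},\qquad\|A_0-U^{-1}\|\le\frac\kappa R\qquad(|t|\le0.9).
\]
In particular $\|A_0U-I\|\le\kappa$. Put $A=\rho^{-1}A_0$ and $\Psi_t(y)=u(t,\Theta_t(p+\rho y))$. Then $|\Psi_t(y)-y|\le140\kappa$ for $|y|\le4$. By the Cauchy estimates, $\Psi_t-\mathrm{id}$ is $140\kappa$-Lipschitz on $|y|\le3$.

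By the contraction principle, for $|u|<2$ the equation $\Psi_t(y)=u$ has a unique solution with $|y|\le3$, holomorphic in $(t,u)$. Since $A(t)$ is invertible, this solution satisfies $x=\Theta_t(p+\rho y)$. This gives (a) and (b).

If $x\in\M$ then $p'=p+\rho y\in\M$, because $\M$ is invariant. The fields commute on $\M$, so $\partial_{t_i}\Theta_t(p')=\xi_i(\Theta_t(p'))$. Differentiating the constant function $y(t,\Theta_t(p'))$ gives (c).
\end{proof}

\subsection{Random first integrals}

Suppose $\cB$ is real. For coefficients $c_\alpha\in\R^m$ put
\begin{equation}\label{eq:z}
  z_c:=\sum_{1\le|\alpha|\le m}c_\alpha y^\alpha,\qquad
  w_c:=(\partial_u^\alpha z_c)_{1\le|\alpha|\le m}.
\end{equation}
The derivatives are taken in the coordinates $(t,u)$. Both $c$ and $w_c$ have the same number $\nu=O(1)$ of entries, and $w_c=\Lambda(t,u)c$ for a $\nu\times\nu$ matrix $\Lambda$.

\begin{Lem}\label{lem:jets}
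For $|t|\le4/5$ and $|u|\le1$ the matrix $\Lambda$ is invertible. The matrices $\Lambda^{\pm1}$ and their first derivatives in $(t,u)$ are $O(1)$ there.
\end{Lem}

\begin{proof}
By Lemma~\ref{lem:chart}(b) and the Cauchy estimates, $\|\partial_uy-I\|\le1/10$ on this set, and all derivatives of $y$ of order at most $m+1$ are $O(1)$. This bounds $\Lambda$ and its first derivatives.

It remains to bound $|\det\Lambda|$ from below. The map $\Lambda$ is a composition of two maps. The first sends $c$ to the derivatives of orders $1,\dots,m$ of the polynomial $\sum c_\alpha y^\alpha$ at the point $y$. It is triangular with diagonal entries $\alpha!$. The second is the chain rule. It is block triangular, and its diagonal blocks are symmetric powers of $\partial_uy$. Both determinants are bounded away from zero.
\end{proof}

\section{Rolle's theorem on average}\label{sec:rolle}

Let $Y$ be a smooth manifold of dimension $\ell\ge2$ with a global frame of vector fields. Let $F=(F',F_\ell):Y\to\R^{\ell-1}\times\R$ be smooth, and assume that
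\begin{equation}\label{eq:compact}
  \{F_1=a_1\}\text{ is compact for every }a_1>0 .
\end{equation}
Let $J$ be the Jacobian determinant of $F$ in the frame, and put $F^+:=(F',J^2)$. Write $\cN(F,a)$ for the number of nondegenerate solutions of $F=a$. The following is a form of the Rolle--Khovanskii lemma.

\begin{Lem}\label{lem:rolle}
Let $a=(a',a_\ell)$ with $a_1>0$. Let $b_j\to a'$ and $0<\e_j\to0$. Suppose that $b_j$ is a regular value of $F'$ and that $(b_j,\e_j)$ is a regular value of $F^+$. Then
\[
  \cN(F,a)\le\liminf_j\cN(F^+,(b_j,\e_j)).
\]
\end{Lem}

\begin{proof}
Fix $K$ nondegenerate solutions of $F=a$. For large $j$ they persist as solutions of $F=(b_j,a_\ell)$ at which $J^2>\e_j$. They lie on the compact smooth curve $\{F'=b_j\}$. They cut the circles containing them into $K$ disjoint open arcs, and $F_\ell$ takes equal values at the two ends of each arc. By Rolle's theorem each arc contains a zero of $J$, and hence a point with $J^2=\e_j$. This point is nondegenerate because the value is regular.
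\end{proof}

Now let $F_c$ depend smoothly on $c\in[0,1]^\nu$ and satisfy \eqref{eq:compact} for each $c$. The function $c\mapsto\cN(F_c,a)$ is lower semicontinuous, so we may define
\[
  I(F):=\sup_{a:\,a_1>0}\ \int_{[0,1]^\nu}\cN(F_c,a)\,dc .
\]

\begin{Lem}\label{lem:average}
$I(F)\le I(F^+)$.
\end{Lem}

\begin{proof}
Consider the triples $(c,b,\e)$ such that $b$ is a critical value of $F'_c$ or $(b,\e)$ is a critical value of $F^+_c$. They form a $\sigma$-compact set, and by Sard's theorem its slice over each $c$ is null. By Fubini's theorem, for almost every $(b,\e)$ both values are regular for almost every $c$.

Given $a$, choose such pairs $(b_j,\e_j)\to(a',0)$ with $\e_j>0$. Lemma~\ref{lem:rolle} applies for almost every $c$, and Fatou's lemma finishes the proof.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{The basic estimate}

Let $\cB$ be a real ball of size at most $R$. Let $W\subset\M$ be a real variety of pure dimension $e\ge m-n$. Put $r=n+e-m$ and let $D\ge d(W)+\deg\vxi$. Let $P=(P_1,\dots,P_r)$ be real rational functions of $(t,x)$ with denominator $\chi$, whose numerators have degree at most $2$ in $t$ and at most $D$ in $x$.

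Call $t\in\R^n$ a \emph{simple solution} if
\begin{itemize}
\item $|t|<3/4$, the point $\phi(t)$ is a smooth point of $W$, and $P(t,\phi(t))=0$;
\item no non-zero $\tau\in\R^n$ with $d\phi(\tau)$ tangent to $W$ is annihilated by the differential of $P(t,\phi(t))$.
\end{itemize}

\begin{Prop}\label{prop:key}
The number of simple solutions is $O(\deg W\cdot D^eT^n)$.
\end{Prop}

\begin{proof}
Fix $K$ simple solutions.

\emph{Step 1: general position.}
Take real polynomials $g_1,\dots,g_{N-e}$ as in the definition of $d(W)$. Take real linear forms $\lambda_1,\dots,\lambda_e$ such that the Jacobian $\Delta$ of $(g,\lambda)$ vanishes identically on no component of $W$. Cramer's rule gives polynomial vector fields $v_1,\dots,v_e$ of degree $O(D)$ with $v_jg_i=0$ and $v_j\lambda_i=\Delta\delta_{ij}$. The set $W\cap\{\Delta\ne0\}$ is smooth, and the $v_j$ form a frame on it.

Near each of our $K$ points $(t,\phi(t))$ consider
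\[
  \Pi:\R^n\times W(\R)\to\R^r\times\M(\R),\qquad\Pi(t,x)=(P(t,x),\Theta_{-t}(x)).
\]
Locally both sides are manifolds of dimension $n+e$. The kernel of the differential of $\Theta_{-t}(x)$ is the tangent space to the graph of $\phi$. So simplicity means that $\Pi$ is a local diffeomorphism.

The set $\{\Delta=0\}$ is nowhere dense in the smooth real locus of $W$. Move $(0,p)$ to a generic nearby value $(b,p')$. Replace $P$ by $P-b$, and $\cB$ by the ball centered at $p'$, which has size at most $2R$. We may thus assume that $\Delta\ne0$ at all $K$ points.

\emph{Step 2: the Rolle induction.}
Take $u,y$ from Lemma~\ref{lem:chart} and $z_c$ from \eqref{eq:z}. Put
\begin{gather*}
  \psi:=(4/5)^2-|t|^2-|u|^2,\qquad F_1:=\psi\Delta^2-s^2,\\
  Y:=\{(t,x,s)\in\R^n\times W(\R)\times\R:\ \psi>0,\ \Delta\ne0\}.
\end{gather*}
Then $Y$ is a manifold of dimension $\ell=n+e+1=1+r+m$, with the frame $\partial_{t_i},v_j,\partial_s$. For $a_1>0$ the inequality $\psi\Delta^2\ge a_1$ defines a compact subset of $\R^n\times W(\R)$, so \eqref{eq:compact} holds. Set
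\[
  F_c:=(F_1,P,z_c):Y\to\R^\ell .
\]

At our $K$ points $y=0$ and $|u|\le1/10$, hence $\psi>0$. For small $a_1>0$ and every $c$, they lift to solutions of $F_c=(a_1,0,0)$ with $s>0$. At each of them the kernel of $dP$ on the tangent space of $\R^n\times W(\R)$ has dimension $m$, and $dy$ is injective on it. A generic linear map $\R^N\to\R^m$ is injective on the image. Also $\partial_sF_1\ne0$. So these solutions are nondegenerate for almost every $c$, and $K\le I(F)$.

Apply Lemma~\ref{lem:average} $m$ times, each time moving one of the remaining components of $z_c$ to the last place. We obtain a family $G_c$ with
\begin{equation}\label{eq:KG}
  K\le I(G).
\end{equation}
The components of $G_c$ are fixed polynomials of degree $O(1)$ in the iterated frame derivatives of $F_1,P$ of order at most $m$, and those of $z_c$ of orders $1,\dots,m$. The undifferentiated $z_c$ no longer occurs.

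\emph{Step 3: the final system is algebraic.}
Call a function of $(t,x,s,w)$, where $w\in\R^\nu$, \emph{admissible} if it is a real polynomial divided by $\chi^{O(1)}$, and the polynomial has degree $O(T)$ in $t$, $O(D)$ in $x$ and $O(1)$ in $(s,w)$. The frame derivatives of $F_1$ and $P$ are admissible. We claim that
\begin{equation}\label{eq:alg}
  G_c=G(t,x,s,w_c)\quad\text{on }Y
\end{equation}
for a map $G$ with admissible components that does not depend on $c$.

By Lemma~\ref{lem:chart}(c), $(\partial_{t_i}+\xi_i)z_c$ vanishes for $x\in\M$. The $\xi_i$ are tangent to $\M$ and commute with $\partial_t$. By induction,
\[
  \partial_t^\beta z_c=(-1)^{|\beta|}\xi_1^{\beta_1}\cdots\xi_n^{\beta_n}z_c\qquad\text{for }x\in\M .
\]
The $v_j$ commute with $\partial_t$ and are tangent to $W\subset\M$, and $z_c$ does not depend on $s$. Hence each frame derivative of $z_c$ in question is zero or equals, on $Y$,
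\[
  \pm v_{j_1}\cdots v_{j_k}\xi_1^{\beta_1}\cdots\xi_n^{\beta_n}z_c,\qquad1\le k+|\beta|\le m .
\]
The operator here acts in $x$, has order at most $m$, has no constant term, and has admissible coefficients. Since $\partial_x=A(t)^{\mathsf T}\partial_u$, the result is a linear form in $w_c$ with admissible coefficients. This proves \eqref{eq:alg}.

\emph{Step 4: from the average to a degree.}
Fix $a$. Let $Z\subset Y\times\R^\nu$ be the set where $G=a$ and $dG$ is surjective. It is a manifold of dimension $\nu$. View $c=\Lambda(t,u)^{-1}w$ as a map on $Z$, and let $Z_0$ be the preimage of $[0,1]^\nu$.

By \eqref{eq:alg}, each nondegenerate solution of $G_c=a$ gives a point of $Z$ lying over $c$. The area formula yields
\[
  \int_{[0,1]^\nu}\cN(G_c,a)\,dc\le\int_{Z_0}|dc_1\wedge\dots\wedge dc_\nu| .
\]
By Lemma~\ref{lem:jets}, the functions $(t,u,w)$ are $O(1)$ on $Z_0$, and each $dc_i$ is a combination of their differentials with coefficients $O(1)$. So the right side is at most
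\[
  O(1)\sum_\pi\int_{Z_0}|d\pi_1\wedge\dots\wedge d\pi_\nu|,
\]
where $\pi$ runs over the choices of $\nu$ of the coordinates $(t,u,w)$. By the area formula again, each integral is $O(1)$ times the largest number of regular points of $\pi|_Z$ in one fiber.

Such a point is a nondegenerate solution of the $\ell+\nu$ admissible equations $G=a$, $\pi=\mathrm{const}$. It is a smooth point of the complex variety $\C^n\times W\times\C^{1+\nu}$, which has dimension $\ell+\nu$. So it is isolated among the complex solutions as well.

Clear denominators and embed $\P^n\times\overline W\times\P^{1+\nu}$ by forms of a multidegree $(k_1,k_2,k_3)=(O(T),O(D),O(1))$ in which all these equations become linear. The image has degree
\[
  \frac{(\ell+\nu)!}{n!\,e!\,(1+\nu)!}\,k_1^nk_2^ek_3^{1+\nu}\deg W=O(\deg W\cdot D^eT^n).
\]
By B\'ezout's theorem this bounds the number of isolated points of any linear section. Hence $I(G)=O(\deg W\cdot D^eT^n)$, and \eqref{eq:KG} finishes the proof.
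\end{proof}

\subsection{Complex balls as real balls}\label{sec:realify}

Identify $\C^N$ with $\R^{2N}$. A variety $W$ is then the real locus of $\hat W=W\times\bar W$, where the bar now conjugates coefficients. We have
\[
  \dim\hat W=2\dim W,\qquad\deg\hat W=(\deg W)^2,\qquad d(\hat W)\le d(W).
\]
On $\hat\M$ take the $2n$ real fields $(\xi_j,\bar\xi_j)/\sqrt2$ and $(i\xi_j,-i\bar\xi_j)/\sqrt2$, of degree at most $2\deg\vxi$. A $\vxi$-ball of size at most $R$ gives the real ball
\[
  \hat\phi(\sigma,\tau)=\Bigl(\phi\bigl(\tfrac{\sigma+i\tau}{\sqrt2}\bigr),\ \bar\phi\bigl(\tfrac{\sigma-i\tau}{\sqrt2}\bigr)\Bigr).
\]
It has size $O(R)$, because the change of time variables is unitary and the flow is a product. The complex points with $|t|\le1/2$ correspond to the real points with $|(\sigma,\tau)|\le1/\sqrt2<3/4$.

\subsection{Proof of Theorem~\ref{thm:main}}

Part (a) is Proposition~\ref{prop:key} with $W=V$ and $r=0$.

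For (b), fix finitely many isolated points, of total multiplicity $K$. The multiplicity of each is the local degree of the map $(t,x)\mapsto\Theta_{-t}(x)$ from $\C^n\times V$ to $\M$. So the ball centered at a generic point $p'\in\M$ close to $p$ has at least $K$ transversal intersections with $V$ in $B^2$. This ball has size at most $2R$. By \S\ref{sec:realify} these intersections are simple solutions for $W=\hat V$, and Proposition~\ref{prop:key} gives $K=O(E^2)$. \qed

\subsection{Proof of Theorem~\ref{thm:betti}}

By \S\ref{sec:realify} it suffices to prove the real statement with any radius $\theta\le1/\sqrt2$ in place of $1/2$. We follow Milnor \cite{Mi}. Put
\[
  f_j(t)=j\sum_iQ_i(t,\phi(t))^2+|t|^2,\qquad K_j=\{t\in B\cap\R^n:f_j\le\theta_j^2\}.
\]
Here $\theta_j<3/4$ decreases to $\theta$, and $\theta_j^2$ is a regular value of $f_j$. The $K_j$ are nested compact manifolds with boundary. Their intersection is our set, which is compact and semianalytic. By continuity of \v Cech cohomology it suffices to bound $b(K_j)$.

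Alexander duality gives $b(K_j)\le b(\partial K_j)$. This is at most the number of critical points of a generic linear function on $\partial K_j$. These are nondegenerate solutions of $n$ equations: $f_j=\theta_j^2$, and the vanishing of $n-1$ directional derivatives of $f_j$.

Differentiation along the leaf acts as $\partial_{t_i}+\xi_i$. So the equations have the form required in Proposition~\ref{prop:key}, with $W=\M$ and $D=2d+d(\M)+\deg\vxi$. The bound $O(E')$ follows. \qed

\section{Lower bounds}\label{sec:lower}

\subsection{Proof of Theorem~\ref{thm:sharp}}

(a) The image under $\phi$ of any real neighborhood of $0$ is Zariski dense in $\M$. So we can choose $H_\M(d)$ points $p_k$ in it, and real polynomials $L_k$ of degree at most $d$, with $L_k(p_l)=\delta_{kl}$.

For a small neighborhood $\phi$ is an immersion. Choose real affine functions $\lambda_{k1},\dots,\lambda_{kn}$ that vanish at $p_k$ and are local coordinates on the leaf there. Then the polynomials $P_j=\sum_kL_k^2\lambda_{kj}$ have a nondegenerate common zero at every $p_k$.

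(b) Use coordinates $a_i,b_i$ for $i\le n$ and $c_j$ for $j\le m-n$. Fix $\Q$-linearly independent reals $\mu_j$. Let $\xi_i=M(a_i\partial_{b_i}-b_i\partial_{a_i})$, and add to $\xi_1$ the term $\e Ma_1\sum_j\mu_jc_j\partial_{c_j}$. These fields commute, and
\[
  a_i=\cos Mt_i,\qquad b_i=\sin Mt_i,\qquad c_j=\exp(\e\mu_j\sin Mt_1)
\]
defines a ball. Its size is $e^{O(M)}$ for $\e=0$, and so by continuity for small $\e>0$.

The ball is then Zariski dense in $\M$, because the functions $e^{\e\mu_jb}$ are algebraically independent over $\C(b)$. Apply (a) in a sufficiently small neighborhood of $0$. Since $\phi$ is periodic under $(2\pi/M)\Z^n$, each zero is repeated at least $\mathrm{const}\cdot M^n$ times in $B^2\cap\R^n$. \qed

\subsection{Proof of Theorem~\ref{thm:square}}

We construct a plane curve that passes $q$ times through the ball, and a polynomial that takes some value very often on each passage. The values differ from one passage to the next. Logarithms that are locally constant on the curve then shift all of them to zero.

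\emph{The curve.} For large $L$ and $1\le j\le2q$ put
\begin{gather*}
  Q(v)=\prod_{i=1}^{2q}(v-L^i),\qquad\tau(v)=4\sum_{i=1}^{2q}\frac{(-1)^iv}{v-L^i},\\
  \cA_j=\{\tfrac12\le|v|L^{-j-1/2}\le2\},\qquad\sigma_j=L^{j(j+1/2)}\prod_{i>j}L^i .
\end{gather*}
As $L\to\infty$, the function $\tau$ tends uniformly on $\cA_j$ to $0$ for even $j$ and to $-4$ for odd $j$. Moreover $|Q|=(1+o(1))\,\sigma_j(|v|L^{-j-1/2})^j$ on $\cA_j$.

Fix $L$ so large that $|\tau|<1/4$ on the even annuli, $|\tau|>3$ on the odd ones, $|Q|<\sigma_j$ on the inner circle of $\cA_j$, and $|Q|>\sigma_j$ on the outer circle. By Rouch\'e's theorem, $Q$ takes each value of modulus $\sigma_j$ exactly $j$ times in $\cA_j$. Hence
\begin{equation}\label{eq:many}
  Q^{-\delta}-\sigma_j^{-\delta}\text{ has }j\delta\text{ zeros in }\cA_j .
\end{equation}

Choose $\eta>0$ with $|\eta v|<1/4$ on all the annuli, and let $C=\{(\tau(v),\eta v)\}\subset\C^2$. Writing $v=t_2/\eta$, this is the irreducible curve of degree $2q+1$ defined by the polynomial $g=t_1Q(v)-Q(v)\tau(v)$. We have $dg\ne0$ on $C$. The even annuli map into $B^2$, and the odd ones map outside the ball $\{|t|<2\}$.

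\emph{The polynomial.} There is a polynomial $w(t)$ of degree at most $\delta+2q$ equal to $Q^{-\delta}$ on $C$. Indeed, $\tau$ has simple poles exactly at the roots of $Q$ and is bounded at infinity. For $k=\delta,\dots,1$ we can therefore cancel the poles of order $k$ by subtracting $\tau^k$ times a polynomial in $v$ of degree less than $2q$. What remains is a polynomial in $v$ of degree less than $2q$.

\emph{The logarithms.} For even $j$ define $\iota_j$ on $C\cap\{|t|<2\}$ to be $1$ when $v$ lies between $\cA_{j-1}$ and $\cA_{j+1}$ (beyond $\cA_{2q-1}$ if $j=2q$), and $0$ otherwise. It is locally constant. By Cartan's Theorem B it extends holomorphically to $\{|t|<2\}$, and then $e^{2\pi i\iota_j}=1+gk_j$ with $k_j$ holomorphic.

Replace $k_j$ by a Taylor polynomial of high degree. We get a polynomial $f_j$ that equals $1$ on $C$ and is uniformly close to $e^{2\pi i\iota_j}$ on $\{|t|\le3/2\}$. On this ball a branch of $\frac1{2\pi i}\log f_j$ is close to $\iota_j$. On $C$ it takes integer values, so it equals $\iota_j$ there. The $f_j$ do not depend on $\delta$.

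\emph{The foliation.} Put
\[
  F=w-\sum_{j\text{ even}}\frac{\sigma_j^{-\delta}}{2\pi i}\log f_j,\qquad
  \xi_k=\partial_{x_k}+\e\,\frac{\partial F}{\partial t_k}(x_1,x_2)\,\partial_{x_3}\quad(k=1,2).
\]
These are commuting rational fields with denominator $\prod f_j$. Their degree is at most $\delta$ plus a constant independent of $\delta$. The map $\phi(t)=(t,\e F(t))$ defines a ball, of size at most $3$ when $\e>0$ is small enough.

For $V=C\times\{0\}$, the points of $\cB^2\cap V$ are the zeros of $F$ on $C\cap B^2$, with the same multiplicities. On $\cA_j$ with $j$ even, $F=Q^{-\delta}-\sigma_j^{-\delta}$. By \eqref{eq:many} there are at least $(2+4+\dots+2q)\delta=q(q+1)\delta$ isolated zeros. \qed

\subsection{The example is extremal}

\begin{Prop}\label{prop:curves}
Let $\M=\C^{n+1}$ and $\xi_i=\partial_{x_i}+f_i\partial_{x_{n+1}}$. Let $\cB$ have size at most $R$, let $V$ be a curve, and put $D=d(V)+\deg\vxi$. Then $\cB^2\cap V$ has $O_R((\deg V)^2D)$ isolated points, counted with multiplicities.
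\end{Prop}

\begin{proof}
Translate $p$ to $0$ and substitute $t=(x_1,\dots,x_n)$ in Lemma~\ref{lem:chart}. The first $n$ components of $y$ then vanish identically. The last one, still denoted $y$, is a first integral defining the leaf. We have $dy=\mu\omega$ with $\omega=dx_{n+1}-\sum f_i\,dx_i$. Put $\psi=(4/5)^2-|t|^2-|u|^2$. By Lemma~\ref{lem:chart} and the Cauchy estimates, $x$, $\mu^{\pm1}$ and $d\mu$ are $O_R(1)$ on $\{\psi\ge0\}$.

Discard the components of $V$ on which $\omega$ vanishes, since they contain no isolated intersections. Take $\Delta$ and $v_1$ for $V$ as in Step~1 above, now with complex coefficients. For generic small $\e>0$, the set $\Gamma=V\cap\{\psi=\e\}$ is a smooth compact real curve avoiding the zeros of $y$, $\Delta$ and $\omega(v_1)$. It has the nonvanishing tangent field $v=i\,\overline{\partial\psi(v_1)}\,v_1$, which is polynomial in $x,\bar x$ of degree $O_R(D)$.

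For a closed plane curve avoiding the origin, the total variation of its argument is at most that of its velocity \cite{Vo,KY}. So by the argument principle the number $K$ of intersections satisfies
\[
  2\pi K\le\int_\Gamma|d\arg y|\le\int_\Gamma|d\arg\mu|+\int_\Gamma|d\arg\omega(v)| .
\]
The first integral on the right is $O_R(\operatorname{length}\Gamma)$. This is $O_R((\deg V)^2)$ by Crofton's formula and B\'ezout's theorem on $\hat V$. The second is at most $\pi$ times the largest number of nondegenerate solutions of $\operatorname{Im}(e^{i\alpha}\omega(v))=0$ on $\Gamma$, over $\alpha\in\R$. By B\'ezout's theorem this is $O_R((\deg V)^2D)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:count}}\label{sec:count}

We follow the induction of \cite[\S6]{B1} and use two of its analytic ingredients. Let $X'\subset B$ be analytic of pure dimension $j$. A \emph{Weierstrass polydisc} for $X'$ is a polydisc $\mathbf D=\mathbf D_z\times\mathbf D_w$ in unitary coordinates, relatively compact in $B$, with $\dim\mathbf D_z=j$ and $X'\cap(\bar{\mathbf D}_z\times\partial\mathbf D_w)=\emptyset$. Its degree is that of the projection $X'\cap\mathbf D\to\mathbf D_z$.
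\begin{enumerate}
\item[(W)] \cite[\S3]{B1} There is a Weierstrass polydisc centered at the origin whose degree and inverse radii are $\poly(\vol X')$. (For $j=n$ this is trivial.)
\item[(I)] \cite[\S6.1]{B1} Let $\mathbf D$ have degree $e$, and let $f:\mathbf D\to\C^{j+1}$ be holomorphic and bounded by $R$. Consider the values of $f$ on the part of $X'$ in the half-size polydisc. Those of degree at most $g$ and log-height at most $h$ lie on a hypersurface of degree $\poly(e,g,h,\log R)$.
\end{enumerate}

Call a quantity \emph{controlled} if it admits a bound as in Theorem~\ref{thm:count}. Let $\cW\subset\C^{N'}$ be irreducible, of dimension $k\ge1$ and of controlled degree. We claim that the points of $\cW$ to be counted lie on a controlled number of proper subvarieties of controlled degree. Applying this at most $N'$ times, starting from $\cW=\C^{N'}$, proves the theorem.

Let $X_j$ be the $j$-dimensional part of $X\cap f^{-1}(\cW)$. Since $f$ has discrete fibers, only $j\le k$ occurs. Near any point of $X_k$ the map $f$ is finite, and it sends $X_k$ onto a union of branches of $\cW$. So the points of $f(X_k)$ have been removed.

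Let $j<k$. By Wirtinger's formula, $\vol(X_j\cap B^2)$ is a sum, over the coordinate projections to $\C^j$, of the integrals of the number of points in a fiber. For almost every fiber these points are isolated in the intersection of $X\cap f^{-1}(\cW)$ with the corresponding affine plane. Theorem~\ref{thm:betti} controls their number, so the volume is controlled.

Apply (W) to the balls of radius $1/4$ centered at the points of a sufficiently fine net in $B^4$. This covers $B^4$ by a controlled number of half-size Weierstrass polydiscs for $X_j$, of controlled degree. In each of them apply (I) to $j+1$ coordinates of $f$ that are algebraically independent on $\cW$. The resulting hypersurfaces do not contain $\cW$, and their intersections with $\cW$ prove the claim. \qed

\begin{thebibliography}{99}

\bibitem{Bi} T.~Bickerton, J.~Harrison, O.~Hornakova, D.~Le-Mar, A.~Natarajan and N.~Potter, \emph{Parameterwise sharpness of Khovanskii's B\'ezout-type bound for Pfaffian functions}, arXiv:2606.24373.

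\bibitem{B1} G.~Binyamini, \emph{Point counting for foliations over number fields}, Forum Math. Pi \textbf{10} (2022); arXiv:2009.00892 (whose numbering we use).

\bibitem{B2} G.~Binyamini, \emph{Log-Noetherian functions}, arXiv:2405.16963.

\bibitem{BS} G.~Binyamini and Y.~Salant, \emph{Sharp zero estimates for trajectories of polynomial vector fields}, arXiv:2609.24148.

\bibitem{GK} A.~Gabrielov and A.~Khovanskii, \emph{Multiplicity of a Noetherian intersection}, in: Geometry of differential equations, Amer. Math. Soc. Transl. Ser.~2, \textbf{186} (1998), 119--130.

\bibitem{Kh} A.~Khovanskii, \emph{Fewnomials}, Transl. Math. Monogr. \textbf{88}, Amer. Math. Soc., 1991.

\bibitem{KY} A.~Khovanskii and S.~Yakovenko, \emph{Generalized Rolle theorem in $\R^n$ and $\C$}, J. Dynam. Control Systems \textbf{2} (1996), 103--123.

\bibitem{Mi} J.~Milnor, \emph{On the Betti numbers of real varieties}, Proc. Amer. Math. Soc. \textbf{15} (1964), 275--280.

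\bibitem{NY} D.~Novikov and S.~Yakovenko, \emph{Trajectories of polynomial vector fields and ascending chains of polynomial ideals}, Ann. Inst. Fourier \textbf{49} (1999), 563--609.

\bibitem{Vo} M.~Voorhoeve, \emph{On the oscillation of exponential polynomials}, Math. Z. \textbf{151} (1976), 277--294.

\end{thebibliography}

\end{document}
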